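\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\ocap}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Embedding minimal actions of amenable groups]{The sharp embedding theorem for minimal actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a minimal action of any countable amenable group $G$ embeds into $([0,1]^d)^G$ whenever its dynamical dimension is less than $d/2$. For groups of locally subexponential growth, the same holds for every action.
\end{abstract}

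\maketitle

\section{Introduction}
Auslander \cite{Au} asked whether every minimal $\Z$-system embeds into the shift on $[0,1]^{\Z}$. Lindenstrauss and Weiss \cite{LW} found an obstruction in Gromov's mean dimension \cite{Gr}, and Lindenstrauss \cite{L} proved a partial converse. The sharp converse is due to Gutman and Tsukamoto \cite{GT}: a minimal $\Z$-system of mean dimension less than $d/2$ embeds into $([0,1]^d)^{\Z}$. This fails at $d/2$ \cite{LT}. For any countably infinite amenable group $G$, Dou \cite{D} constructed minimal subshifts of arbitrary mean dimension, so the obstruction is present for all these groups. We study the converse problem:

When does a minimal $G$-system embed into $([0,1]^d)^G$?

Gutman, Qiao and Tsukamoto \cite{GQT} obtained the bound $d/2$ for $\Z^k$-actions with the marker property. Naryshkin \cite{N} obtained it for free actions of amenable groups with the uniform Rokhlin property and comparison, and Gutman and Liu \cite{GuL} showed that the embeddings are then generic. It is not known whether every free minimal action satisfies these hypotheses.

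For general minimal actions, mean dimension cannot give the answer. Suppose that $G$ has an infinite normal subgroup $N$ of infinite index. A minimal $G/N$-system of mean dimension greater than $d$ has mean dimension zero as a $G$-system. It does not embed into $([0,1]^d)^G$, because its image would lie in the set $([0,1]^d)^{G/N}$ of $N$-fixed points.

After a counterexample of Dranishnikov and Levin \cite{DL} for free nonminimal $\Z$-actions, Meyerovitch \cite{M} introduced the \emph{dynamical dimension} $\dim(X,G)$. It is at least $\mdim(X,G)$, with equality under the uniform Rokhlin property, and it is at most $d$ if $(X,G)$ embeds into $([0,1]^d)^G$. He showed that $\dim(X,G)<d/2$ gives an equivariant map into this shift which is an isomorphism for every invariant measure, and an embedding if the system is distal. Shi \cite{S} obtained an embedding for every $\Z$-system with $\dim(X,\Z)<d/2$.

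Our main result covers all minimal actions of all countable amenable groups. For $f:X\to\R^d$, write $I_f(x)=(f(gx))_{g\in G}$.

\begin{theorem}\label{main}
Let $G$ be a countable amenable group and $(X,G)$ a minimal system with $\dim(X,G)<d/2$. Then the maps $f$ for which $I_f$ is an embedding form a dense $G_\delta$ subset of $C(X,[0,1]^d)$.
\end{theorem}

Say that $(X,G)$ has the \emph{weak marker property} if for each $n$ there is an open set $U$ which has $n$ pairwise disjoint translates and satisfies $GU=X$. This holds for extensions of infinite minimal systems, and for actions of infinite groups with the marker property.

\begin{theorem}\label{second}
Let $G$ be a countable amenable group and $(X,G)$ a system with $\dim(X,G)<d/2$.
\begin{enumerate}
\item If $(X,G)$ has the weak marker property, then it embeds into $([0,1]^d)^G$.
\item If every finitely generated subgroup of $G$ has subexponential growth, then the conclusion of Theorem \ref{main} holds.
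\end{enumerate}
\end{theorem}

Thus a minimal system embeds into some cubical shift if and only if $\dim(X,G)<\infty$, and the least possible $d$ satisfies
$$\dim(X,G)\le d\le 2\dim(X,G)+1.$$
The upper bound is attained by the examples of \cite{LT}. Part (1) of Theorem \ref{second} contains Naryshkin's embedding theorem for amenable groups. Part (2) extends Shi's theorem to all actions of $\Z^k$, of nilpotent groups and of groups of intermediate growth. We do not decide whether $\dim=\mdim$ for every free minimal action.

The proof of Theorem \ref{main} does not use F{\o}lner tilings. We cut each orbit into cells of arbitrary shape, and attach to each cell one real number which records its excess or shortage of dimension. Cells with an excess send part of their data to cells with a shortage, in the spirit of the weight redistribution in \cite{GLT,GT}. The routing depends only on these real numbers, which are written on a small marker set, as the tilings are in \cite{N}.

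The routing comes from a comparison theorem for subshifts of $\R^G$. Its model is the zero-dimensional theorem of Glasner and Liu \cite{GL}, from whom we take the idea of iterating an implication of the form $3a\le 2b\Rightarrow a\le b$. Our subshifts may be infinite-dimensional and have large stabilizers. Using a left order on a free group, we prove the implication for them with an additive loss that stays bounded under iteration. Part (2) of Theorem \ref{second} has a separate proof, in which Shi's linear sliding block code is replaced by a polynomial one.

Section 2 contains the preliminaries, and section 3 the comparison theorem. The embeddings are constructed in section 4.

\section{Preliminaries}
\subsection{Amenable groups and $G$-systems}
Throughout, $G$ is a countable amenable group with identity $e$. A $G$-system $(X,G)$ is an action of $G$ by homeomorphisms on a nonempty compact metric space $(X,\rho)$. Its invariant probability measures form a nonempty compact set $M(X,G)$, and every invariant measure on a factor of $X$ lifts to $X$. The \emph{capacity} of a Borel set $E$ is
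$$\ocap(E)=\sup_{\mu\in M(X,G)}\mu(E).$$
We abbreviate upper and lower semicontinuous to u.s.c.\ and l.s.c.

\begin{lemma}\label{average}
Let $u:X\to\R$ be bounded and u.s.c., with $\int u\,d\mu<c$ for all $\mu\in M(X,G)$. Then there are a continuous $v\ge u$ and a finite set $F\subset G$ containing $e$ such that
$$\sum_{g\in F}v(gx)<c|F|\quad\text{for all }x\in X.$$
If $u$ vanishes outside a compact subset of an open set $V$, then $v$ may be taken to vanish outside $V$.
\end{lemma}
\begin{proof}
Take continuous functions $v_n$ decreasing to $u$. For the last assertion, multiply them by a cutoff function. The open sets $\{\mu:\int v_n\,d\mu<c\}$ increase and cover $M(X,G)$, so one of them is everything. Let $v$ be the corresponding $v_n$. If the inequality failed for every set in a F{\o}lner sequence, a limit of empirical measures would give $\mu\in M(X,G)$ with $\int v\,d\mu\ge c$. A right translation of $F$ makes it contain $e$.
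\end{proof}

The shift on $(\R^d)^G$ is $h(x_g)_g=(x_{gh})_g$, so that $I_f$ is equivariant. We use maximum norms, and put
$$\osc(f,\epsilon)=\sup\{\|f(x)-f(y)\|:\rho(x,y)\le\epsilon\}.$$
For closed sets $Q\subset X\times X$ and $E\subset X$, let $\mathcal O(Q,E)$ be the set of $f\in C(X,\R^d)$ such that for every $(x,y)\in Q$ there is $g\in G$ with
$$gx\notin E,\qquad gy\notin E,\qquad f(gx)\ne f(gy).$$
This is an open condition on $(f,x,y)$ and $Q$ is compact, so $\mathcal O(Q,E)$ is open. With $Q_n=\{(x,y):\rho(x,y)\ge1/n\}$, the set
$$\mathcal E_d=\{f:I_f\text{ is injective}\}=\bigcap_n\mathcal O(Q_n,\emptyset)$$
is therefore a $G_\delta$ set. If $\mathcal E_d\neq\emptyset$, rescaling gives an embedding into $([0,1]^d)^G$. If $\mathcal E_d$ is dense in $C(X,\R^d)$, the conclusion of Theorem \ref{main} follows.

\subsection{Markers}
A \emph{marker} is an open set $U$ with $GU=X$. By compactness, finitely many translates of a marker cover $X$, and every marker contains the closure of a marker. In particular $\inf_\mu\mu(U)>0$. Conversely, an open set $U$ with $\mu(U)>0$ for all $\mu\in M(X,G)$ is a marker, since otherwise $X\setminus GU$ would carry an invariant measure.

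\begin{lemma}\label{markers}
Suppose that $(X,G)$ has the weak marker property. For any positive numbers $\delta_1,\delta_2,\ldots$, every marker contains pairwise disjoint markers $V_1,V_2,\ldots$ with $\ocap(V_n)\le\delta_n$.
\end{lemma}
\begin{proof}
Let $W$ be a marker, with $KW=X$ for a finite set $K$. For any marker $U$, the set $W\cap K^{-1}U$ is a marker of capacity at most $|K|\ocap(U)$, and $\ocap(U)$ can be made arbitrarily small. Hence there is a marker $V_1$ with $\overline{V_1}\subset W$ and $\ocap(\overline{V_1})<\min(\delta_1,\inf_\mu\mu(W))$. Then $W\setminus\overline{V_1}$ is a marker, and we continue inside it.
\end{proof}

\subsection{Dynamical dimension}
Following \cite{M}, define
$$\dim(X,G)=\sup_\alpha\inf_{\beta\succ\alpha}\sup_{\mu\in M(X,G)}\int\Big(\sum_{V\in\beta}1_V-1\Big)d\mu,$$
where $\alpha$ and $\beta$ are finite open covers of $X$ and $\beta$ refines $\alpha$. We use it through the following simplex coding, as in \cite{S}. Let $\Delta_q\subset\R^q$ be the standard simplex. For $p\in\Delta_q$, let $\dim p$ be the dimension of the smallest face containing $p$.

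\begin{lemma}\label{coding}
Let $c>\dim(X,G)$ and $\epsilon>0$. There are an integer $q$, a continuous $\phi:X\to\Delta_q$ and a u.s.c.\ function $\kappa:X\to\{0,\ldots,q-1\}$ such that:
\begin{enumerate}
\item $\dim\phi(x)\le\kappa(x)$, and $\int\kappa\,d\mu<c$ for all $\mu\in M(X,G)$;
\item $\phi(x)=\phi(y)$ implies $\rho(x,y)<\epsilon$;
\item for each $f_0\in C(X,\R^d)$ there is a linear map $\Lambda:\R^q\to\R^d$ with $\|\Lambda\phi-f_0\|\le\osc(f_0,\epsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a cover by nonempty open sets $V_1,\ldots,V_q$ of diameter less than $\epsilon$ for which all the integrals in the definition are less than $c$. Let $\phi=(\phi_k)$ be a partition of unity with $\supp\phi_k\subset V_k$, and put $\kappa=\sum_k1_{\supp\phi_k}-1$. For (3), send the $k$th vertex to a point of $f_0(V_k)$.
\end{proof}

\section{Comparison in subshifts}
In this section $Z\subset\R^G$ is a nonempty compact invariant set with $0\notin Z$. Let $D$ be the indicator function of the marker $\{z\in Z:z_e\ne0\}$.

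The amenable group $\tilde G=G\times\Z$ acts on $\tilde Z=Z\times\Z$; its identity is also denoted by $e$. The sets $Z\times\{j\}$ are called \emph{sheets}. For a set $A\subset\tilde Z$ meeting finitely many sheets, let $m_A(z)=|\{j:(z,j)\in A\}|$.

Let $A$ be compact and let $B$ be open and relatively compact. Write $A\prec B$ if there are finitely many open sets $O_\ell$ covering $A$ and elements $\gamma_\ell\in\tilde G$ such that the sets $\gamma_\ell O_\ell$ are pairwise disjoint subsets of $B$. By shrinking and thickening, it is equivalent to use compact sets covering $A$, or compact sets whose interiors cover $A$.

\begin{lemma}\label{calculus}
\begin{enumerate}
\item Let $\gamma\in\tilde G$, $A'=A\setminus\gamma^{-1}B$ and $B'=B\setminus\gamma A$. If $B''$ is open and disjoint from $B$, and $A'\prec B'\cup B''$, then $A\prec B\cup B''$.
\item If $m_A\le m_B$, then $A\prec B$.
\item If $A\prec B$, $m_{A_1}\le m_A$ and $m_B\le m_{B_1}$, then $A_1\prec B_1$.
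\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take compact sets $C_\ell$ witnessing $A'\prec B'\cup B''$ whose interiors cover $A'$. Add the piece $A\setminus\bigcup_\ell\operatorname{int}C_\ell$. Its image under $\gamma$ lies in $B\cap\gamma A$, which misses $B'\cup B''$.

(2) Apply the operation in (1) successively with $\gamma=(e,j)$ for all $j$ in a large interval. It preserves $m_B-m_A$. At the end no set $\{z\}\times\Z$ meets both remainders, so the remainder of $A$ is empty.

(3) Take compact witnesses $C_\ell$ whose interiors cover $A$. By (2), $A_1\prec\bigcup\operatorname{int}C_\ell$ and $\bigcup\gamma_\ell C_\ell\prec B_1$. Compose the three families of translations.
\end{proof}

Let $a$ and $b$ be bounded functions $Z\to\{0,1,2,\ldots\}$, with $a$ u.s.c.\ and $b$ l.s.c. We write $a\prec b$ if $A\prec B$ for some, equivalently all, $A$ and $B$ with $m_A=a$ and $m_B=b$. Whenever we write $a\prec b$, the functions are understood to be of these types. By placing summands on separate sheets, we see that such relations can be added, and that a summand on either side can be replaced by its composition with an element of $G$.

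The next lemma uses distinct thresholds for distinct coordinates, as in the Ostrand--Kolmogorov method (see \cite{M}).

\begin{lemma}\label{cutoff}
Let $K_\sigma\subset V_\sigma$ be finitely many pairs consisting of a compact and an open subset of $\tilde Z$. There are continuous $\theta_\sigma:\tilde Z\to[0,1]$, equal to $1$ on $K_\sigma$ and compactly supported in $V_\sigma$, and compact sets $Y_\sigma\supset\{0<\theta_\sigma<1\}$, such that $\sum_\sigma m_{Y_\sigma}\prec D$.
\end{lemma}
\begin{proof}
Treating each sheet separately, we may work in $Z$. Cover $K_\sigma$ by finitely many boxes $\{z:|z_g-c_g|<r\text{ for }g\in F\}$, with $F$ finite, such that the closed box of radius $2r$ lies in $V_\sigma$. For each box and each $g\in F$, choose a closed interval in $(c_g-2r,c_g-r)$ and another in $(c_g+r,c_g+2r)$. Choose them so that all the intervals, for all $\sigma$, are pairwise disjoint and do not contain $0$.

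Take the trapezoid function of $z_g$ which rises from $0$ to $1$ on the first interval and falls to $0$ on the second. Let $\theta_\sigma$ be the maximum, over the boxes for $\sigma$, of the minimum of these functions over $g\in F$. Let $Y_\sigma$ be the union of the sets $\{z:z_g\in I\}$ over the coordinates $g$ and their intervals $I$ used for $\sigma$. These sets translate to the pairwise disjoint subsets $\{z_e\in I\}$ of $\{z_e\ne0\}$.
\end{proof}

The following is the analogue of \cite[Theorem B]{GL}. Its first step is a continuous form of the familiar use of amenability to orient trees, which goes back to Adams \cite{Ad}.

\begin{lemma}\label{halving}
If $3a\prec2b$, then $a\prec b+2D$.
\end{lemma}
\begin{proof}
Take $A$ and $B$ with $m_A=a$ and $m_B=b$. The hypothesis gives finitely many open sets $O_\ell$ and elements $\gamma_\ell$ with $\gamma_\ell O_\ell\subset B$, such that each point of $A$ lies in at least three of the $O_\ell$ and each point of $B$ lies in at most two of the $\gamma_\ell O_\ell$. Choose continuous $s_\ell:\tilde Z\to[0,1]$, vanishing outside $O_\ell$, so that at each point of $A$ at least three of them equal $1$.

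For $v\in\tilde Z$, define a graph $\Gamma(v)$ on the vertex set $\tilde G$, allowing loops and multiple edges. It has an edge from $h$ to $h'$ with label $(\ell,\ell')$ whenever
$$\ell\ne\ell',\qquad \gamma_\ell h=\gamma_{\ell'}h',\qquad hv\in O_\ell,\qquad h'v\in O_{\ell'}.$$
The same edge traversed backwards has label $(\ell',\ell)$. Right multiplication by $h$ identifies $\Gamma(hv)$ with $\Gamma(v)$.

{\bf Step 1. Vertices on no cycle.} Call an oriented edge of a finite graph \emph{heavy} if, after the edge is deleted, the component of its terminal vertex is at least as large as that of its initial vertex. Every edge has at least one heavy orientation. At most one heavy edge leaves a vertex lying on no cycle: if there were two, the branch beyond each would be strictly larger than the branch beyond the other.

Choose a finite $F\subset\tilde G$ with $|F\cap\gamma_{\ell'}^{-1}\gamma_\ell F|>\frac9{10}|F|$ for all $\ell,\ell'$. For $t\in(0,1)$ and $k\in\tilde G$, let $\Gamma(v,t,k)$ be the subgraph with vertex set $Fk$ formed by the edges for which $s_\ell(hv)>t$ and $s_{\ell'}(h'v)>t$. Let $n_\ell(v,t)$ be the number of $k$ for which $\Gamma(v,t,k)$ has a heavy edge leaving $e$ whose label begins with $\ell$. Put
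$$o_\ell(v)=\frac1{|F|}\int_0^1n_\ell(v,t)\,dt,\qquad \beta_\ell=s_\ell-o_\ell.$$
The integrand depends only on which of finitely many continuous functions of $v$ exceed $t$. Hence $\beta_\ell$ is continuous.

The two ends of an edge lie together in $Fk$ for more than $\frac9{10}|F|$ values of $k$. Therefore
\begin{equation}\label{edge}
o_\ell(v)+o_{\ell'}(u)\ge\tfrac9{10}\min(s_\ell(v),s_{\ell'}(u))
\end{equation}
whenever $\ell\ne\ell'$ and $\gamma_\ell v=\gamma_{\ell'}u$. Define
$$P_\ell=\{v:\beta_\ell(v)>\tfrac12,\ \beta_{\ell'}(\gamma_{\ell'}^{-1}\gamma_\ell v)<\tfrac12\text{ for all }\ell'\ne\ell\}.$$
Each $P_\ell$ is an open subset of $O_\ell$, and the sets $\gamma_\ell P_\ell$ are pairwise disjoint.

Suppose that $v\in A$ and that $e$ lies on no cycle of $\Gamma(v)$. Since $e\in Fk$ for exactly $|F|$ values of $k$, we have $\sum_\ell o_\ell(v)\le1$. So some $\ell$ satisfies $s_\ell(v)=1$ and $o_\ell(v)\le\frac13$. Then $\beta_\ell(v)\ge\frac23$, while \eqref{edge} gives $\beta_{\ell'}(\gamma_{\ell'}^{-1}\gamma_\ell v)\le\frac1{10}+\frac13<\frac12$ for $\ell'\ne\ell$. Thus $v\in P_\ell$.

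{\bf Step 2. Prices on cycles.} Let $\mathbb F$ be the free group generated by the labels, with $(\ell',\ell)=(\ell,\ell')^{-1}$. Free groups are left orderable; fix a left-invariant total order on $\mathbb F$.

By Step 1, for each $v$ in the compact set $A\setminus\bigcup P_\ell$ there is a cycle $\sigma$ in $\Gamma(v)$, with vertices $e=h_0,h_1,\ldots,h_k,h_{k+1}=e$ and labels $\omega_0,\ldots,\omega_k$. The word $\omega_0\cdots\omega_k$ is reduced. Reversing the cycle if necessary, assume that $\omega_0\cdots\omega_k<1$. The set $V_\sigma$ of points whose graph contains this labelled cycle is open. Choose finitely many cycles $\sigma$ and compact sets $K_\sigma\subset V_\sigma$ which cover $A\setminus\bigcup P_\ell$, and apply Lemma \ref{cutoff}.

A \emph{position} is a pair $\alpha=(\sigma,i)$ with $0\le i\le k$. Its label is $\omega_\alpha=\omega_i$, and its successor is $\alpha^+=(\sigma,i+1\bmod(k+1))$. Its \emph{price} is the element
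$$p_{(\sigma,0)}=1,\qquad p_{(\sigma,i)}=\omega_i\omega_{i+1}\cdots\omega_k\quad(i\ge1)$$
of $\mathbb F$. Then
\begin{equation}\label{price}
p_\alpha\ge\omega_\alpha p_{\alpha^+}.
\end{equation}
Equality holds exactly when $i\ge1$. In that case the reduced word $p_\alpha$ begins with $\omega_\alpha$, and $p_{\alpha^+}$ does not begin with $\omega_\alpha^{-1}$.

For each $\sigma$, choose $1>t_0>\cdots>t_k>0$. Say that $(\sigma,i)$ is \emph{active} at $v$ if $\theta_\sigma(h_i^{-1}v)\ge t_i$. Let $Y$ be the union, over all $\sigma$, of the compact sets
$$h_i\{\theta_\sigma=t_i\}\quad(0\le i<k),\qquad h_k\{t_k\le\theta_\sigma\le t_0\}.$$
After translation by the $h_i^{-1}$, the sets belonging to $\sigma$ lie in $Y_\sigma$ and cover each point at most twice. Hence $m_Y\prec2D$.

Outside $Y$ the set of active positions is locally constant. Moreover, if $(\sigma,i)$ is active at $v\notin Y$, then its successor is active at $h_{i+1}h_i^{-1}v$. For $i<k$ this follows from $t_{i+1}<t_i$, and for $i=k$ from the definition of $Y$.

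{\bf Step 3. The assignment.} At each $v\notin Y$ with an active position, select the active position of least price, breaking ties by a fixed enumeration. Let $O'_\ell$ consist of the points $v\notin Y$ such that either the label of the selected position begins with $\ell$, or no position is active and $v\in P_\ell$. These sets are open, they cover $A\setminus Y$, and $O'_\ell\subset O_\ell$. As $m_Y\prec2D$, it remains to show that the sets $\gamma_\ell O'_\ell$ are pairwise disjoint.

Suppose that $\gamma_\ell v=\gamma_{\ell'}u$ with $\ell\ne\ell'$, $v\in O'_\ell$ and $u\in O'_{\ell'}$. By Step 1, at least one of these points has an active position. Say that $\alpha$ is selected at $v$. The point $\gamma_\ell v$ lies in no set $\gamma_jO_j$ with $j\ne\ell,\ell'$. So the label of $\alpha$ is $\omega=(\ell,\ell')$, and $\alpha^+$ is active at $u$. In the same way, the position $\tau$ selected at $u$ has label $\omega^{-1}$, and $\tau^+$ is active at $v$. By \eqref{price} and the minimality of the selected prices,
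$$p_\alpha\ge\omega p_{\alpha^+}\ge\omega p_\tau\ge p_{\tau^+}\ge p_\alpha.$$
All these are equalities. Hence $p_\tau=p_{\alpha^+}$, although $p_\tau$ begins with $\omega^{-1}$ and $p_{\alpha^+}$ does not. This is a contradiction.
\end{proof}

\begin{lemma}\label{small}
For each positive integer $n$ there is a positive integer $M$ such that $Ma\prec n$ implies $a\prec5D$.
\end{lemma}
\begin{proof}
There is a finite $K\subset G$ with $1\le\sum_{g\in K}D\circ g$. Choose $h$ with $2^h\ge n|K|$ and put $M=3^h$. If $Ma\prec n$, then $3^ha\prec(2^h+4)D$. By Lemma \ref{halving}, for $j\ge1$,
$$3^ja\prec(2^j+4)D\quad\Longrightarrow\quad3^{j-1}a\prec(2^{j-1}+4)D.$$
Descending to $j=1$ gives $a\prec5D$.
\end{proof}

\begin{lemma}\label{cancel}
Let $a,c$ be u.s.c.\ and $b,c'$ l.s.c., with $c'\le c$. If $a+c\prec b+c'$, then $a\prec b+5D$.
\end{lemma}
\begin{proof}
Represent $a,b,c$ by sets $A,B,C$ on separate sheets, and $c'$ by an open set $C'\subset C$. Take open sets $O_\ell$ witnessing $A\cup C\prec B\cup C'$. Let $\pi$ be the partial map equal to $\gamma_\ell^{-1}$ on $\gamma_\ell O_\ell$. Its image contains $A\cup C$.

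Let $\Omega$ be the union of the sheets meeting $A$. Since $\pi$ is undefined on $\Omega$, the open sets $R_j=\pi^{-j}(\Omega)$, $j\ge1$, are pairwise disjoint. Each $R_j$ is a finite disjoint union of open sets on which $\pi^j$ is a translation.

Let $M$ be given by Lemma \ref{small} for some $n\ge\max c'$, and consider the compact set
$$A'=A\setminus\bigcup_{j=1}^M\pi^j(R_j\cap B).$$
Taking successive preimages, and using $C'\subset C$, we see that $A'\subset\pi^j(R_j\cap C')$ for $j=1,\ldots,M$. Thus $Mm_{A'}\prec c'$, and so $m_{A'}\prec5D$. The set $A\setminus A'$ is covered by finitely many open sets with pairwise disjoint translates in $B$.
\end{proof}

The last step combines greedy exhaustion, as in \cite{DZ}, with the rounding of a real-valued flow, a device used in \cite{MU}.

\begin{theorem}\label{comparison}
Let $a,b:Z\to\{0,1,2,\ldots\}$ be bounded, with $a$ u.s.c.\ and $b$ l.s.c. If $\int a\,d\mu<\int b\,d\mu$ for all $\mu\in M(Z,G)$, then $a\prec b+5D$.
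\end{theorem}
\begin{proof}
By Lemma \ref{average} applied to $a-b$, the hypothesis holds for all $\mu\in M(Z,G_0)$, where $G_0$ is generated by some finite symmetric set $K$. Let $M$ be given by Lemma \ref{small} for $n=|K|+6$.

Represent $a,b$ by $A_0,B_0$. Enumerate $G_0\times\Z$ as $\gamma_0,\gamma_1,\ldots$, and put
$$A_{j+1}=A_j\setminus\gamma_j^{-1}B_j,\qquad B_{j+1}=B_j\setminus\gamma_jA_j.$$
For $\mu\in M(Z,G_0)$, the positive number $\int(m_{B_j}-m_{A_j})\,d\mu$ does not depend on $j$. No orbit of $G_0\times\Z$ meets both $\bigcap A_j$ and $\bigcap B_j$. Hence $\int m_{A_j}\,d\mu$ decreases to $0$ for ergodic $\mu$, and then for all $\mu\in M(Z,G_0)$. By semicontinuity and compactness, some $a'=m_{A_j}$ satisfies $\int Ma'\,d\mu<1$ for all these $\mu$. By Lemma \ref{calculus}(1), it suffices to prove that $a'\prec5D$.

Apply Lemma \ref{average} to $G_0$. It gives a continuous $v\ge Ma'$ and a finite $F\subset G_0$ with $|F|^{-1}\sum_{g\in F}v\circ g<1$. Write each $g\in F$ as a word in $K$ and expand $v-v\circ g$ as a telescoping sum. We obtain continuous functions $v_s$ such that
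$$Ma'+\sum_{s\in K}v_s\circ s<1+\sum_{s\in K}v_s.$$
Adding constants, assume that $v_s>0$. The function $c_s=\lfloor v_s\rfloor$ is u.s.c., the function $c'_s=\lceil v_s\rceil-1$ is l.s.c., and $0\le c_s'\le c_s$. Moreover,
$$Ma'+\sum_sc_s\circ s\le1+|K|+\sum_sc'_s.$$
Thus $Ma'+\sum c_s\prec1+|K|+\sum c'_s$. Lemma \ref{cancel} and $D\le1$ give $Ma'\prec|K|+6$. By the choice of $M$, $a'\prec5D$.
\end{proof}

\section{Construction}
\subsection{Separating points with side information}
We first separate points at a fixed scale, with the help of seven auxiliary functions supported on a small marker. The values of $f$ on a small set $E$ are not used, so that the auxiliary functions can later be written there.

\begin{proposition}\label{relative}
Let $E\subset X$ be closed, with
\begin{equation}\label{budget}
\dim(X,G)+d\ocap(E)<d/2.
\end{equation}
For each $\epsilon>0$ there is $\delta>0$ such that every marker $V$ with $\ocap(V)\le\delta$ admits a map $\xi\in C(X,\R^7)$, vanishing outside $V$, with the following property. For every $f_0\in C(X,\R^d)$ there is $f\in C(X,\R^d)$ with $\|f-f_0\|\le\osc(f_0,\epsilon)+\epsilon$ such that $\rho(x,y)<\epsilon$ whenever
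\begin{equation}\label{same}
I_\xi(x)=I_\xi(y)\quad\text{and}\quad f(gx)=f(gy)\text{ for all $g$ with }gx,gy\notin E.
\end{equation}
\end{proposition}
\begin{proof}
Choose $q,\phi,\kappa$ as in Lemma \ref{coding} and $\eta>0$ so that the u.s.c.\ function
$$u=\kappa+d1_E-d/2$$
has integral at most $-\eta$ for every invariant measure. Put $C=q+d$ and choose $\delta>0$ with $(6C+2)\delta<2\eta$. Let $V$ be a marker with $\ocap(V)\le\delta$.

{\bf Step 1. Cells.} Choose a continuous $\psi:X\to[0,1]$ with $\supp\psi\subset V$, and $g_1,\ldots,g_r\in G$ with $X=\bigcup_ig_i\{\psi=1\}$. Put $\psi_i(x)=\psi(g_i^{-1}x)$. Choose pairwise disjoint intervals $[t_i,t_i']\subset(0,1)$ and continuous $\theta_i:[0,1]\to[0,1]$ equal to $0$ on $[0,t_i]$ and to $1$ on $[t_i',1]$. Define
\begin{align*}
w_i&=\theta_i(\psi_i)\prod_{j<i}(1-\theta_j(\psi_j)),\\
S_i&=\{\psi_i\ge t_i,\ \psi_j\le t_j'\text{ for }j<i\},\\
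T_i&=\{\psi_i>t_i',\ \psi_j<t_j\text{ for }j<i\}.
\end{align*}
The $w_i$ form a partition of unity. The function $w_i$ vanishes outside the closed set $S_i$ and equals $1$ on the open set $T_i$. The cell with center $x$ consists of the indices $i$ with $g_ix\in S_i$. It is empty unless $\psi(x)>0$. Its data is the vector
$$\Phi(x)=(\Phi_i(x))_{i=1}^r\in(\R^q)^r,\qquad\Phi_i(x)=w_i(g_ix)\phi(g_ix).$$
Note that
\begin{equation}\label{recover}
\phi(x)=\sum_i\Phi_i(g_i^{-1}x).
\end{equation}

Let $\tau(x)$ be the number of $i$ with $\psi_i(x)\in[t_i,t_i']$. Since the intervals are disjoint, $\int\tau\,d\mu\le\mu(V)\le\delta$ for all invariant $\mu$. If $\tau(x)=0$, then $x$ lies in exactly one $S_i$, and it lies in the corresponding $T_i$. In general $x$ lies in at most $1+\tau(x)$ of the $S_i$, because every such index except the largest has $\psi_i(x)\in[t_i,t_i']$.

{\bf Step 2. The excess of a cell.} Let $u_i$ equal $u$ on $T_i$, $C$ on $S_i\setminus T_i$, and $0$ outside $S_i$. Each $u_i$ is u.s.c., and Step 1 gives $\sum_iu_i\le u+3C\tau$. The u.s.c.\ function
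$$\nu(x)=1_{\supp\psi}(x)+2\sum_iu_i(g_ix)$$
vanishes outside $\supp\psi$. For every invariant $\mu$,
$$\int\nu\,d\mu\le-2\eta+(6C+1)\delta<-\delta.$$
By Lemma \ref{average} there is a continuous $\lambda\ge\nu$, vanishing outside $V$, with $\int\lambda\,d\mu<-\delta$ for all $\mu\in M(X,G)$.

Consider points $x,y$ with $I_\psi(x)=I_\psi(y)$ and $\lambda(x)=\lambda(y)$. Put
\begin{gather*}
J=\{i:g_ix\in T_i\},\qquad J'=\{i:g_ix\in S_i\setminus T_i\},\\
J_0=\{i\in J:g_ix,g_iy\notin E\}.
\end{gather*}
The sets $J$ and $J'$ are the same for $y$. For $i\in J$, let $\sigma_i$ and $\sigma_i'$ be the smallest faces of $\Delta_q$ containing $\phi(g_ix)$ and $\phi(g_iy)$. Then $\Phi(x)-\Phi(y)$ lies in the linear span $L$ of
$$\prod_{i\in J}(\sigma_i-\sigma_i')\times\prod_{i\in J'}\R^q\times\prod_{i\notin J\cup J'}\{0\}.$$
These subspaces $L$ belong to a finite family $\mathcal L$. If $J\cup J'\ne\emptyset$, then $\psi(x)=\psi(y)>0$, and
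\begin{align*}
\dim L-d|J_0|&\le1+\sum_{i\in J}\big(\kappa(g_ix)+\kappa(g_iy)\big)+q|J'|-d|J_0|\\
&\le1+\sum_{i\in J}\big(u(g_ix)+u(g_iy)\big)+2C|J'|=\frac{\nu(x)+\nu(y)}2.
\end{align*}
If $J\cup J'=\emptyset$, then $L=0$ and $\nu(x)\ge0$. In both cases
\begin{equation}\label{excess}
\dim L-d|J_0|\le\lfloor\lambda(x)\rfloor.
\end{equation}

{\bf Step 3. Routing.} Let $Z=I_\lambda(X)\subset\R^G$. Every $\mu\in M(Z,G)$ lifts to $X$, so $\int z_e\,d\mu<-\delta$ and $\int D\,d\mu\le\delta$. In particular $0\notin Z$. Put
$$a(z)=\max(\lfloor z_e\rfloor,0),\qquad b(z)=\max(\lceil-z_e\rceil-1,0).$$
Then $a$ is u.s.c., $b$ is l.s.c., and
\begin{equation}\label{ab}
ab=0,\qquad\lfloor z_e\rfloor\le a(z)-b(z)\le z_e+D(z).
\end{equation}
Theorem \ref{comparison} therefore gives $A\prec B$, where
\begin{align*}
A&=\{(z,j):1\le j\le a(z)\},\\
B&=\{(z,j):1\le j\le b(z)\}\cup\{(z,j):z_e\ne0,\ -5\le j\le-1\}.
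\end{align*}
Take compact sets $A_\ell\subset A$ covering $A$ whose translates by elements $(h_\ell,k_\ell)\in\tilde G$ are pairwise disjoint in $B$.

Let $N$ be an integer bounding $a$ and $b$. Choose linear functionals $\chi_1,\ldots,\chi_N$ on $(\R^q)^r$, one at a time, so that for all $L\in\mathcal L$ and $0\le k\le N$ the subspace
$$L^{(k)}=L\cap\ker\chi_1\cap\cdots\cap\ker\chi_k$$
has dimension $\max(\dim L-k,0)$. By the Tietze theorem there is a continuous $H:X\times\Z\to\R$ such that $H(x,j)=0$ when $(I_\lambda(x),j)\notin B$, and
\begin{equation}\label{route}
H(h_\ell x,j+k_\ell)=\chi_j(\Phi(x))\quad\text{when }(I_\lambda(x),j)\in A_\ell.
\end{equation}
Indeed, these conditions are imposed on pairwise disjoint closed sets. Define
$$\xi=(\psi,\lambda,H(\cdot,-1),\ldots,H(\cdot,-5)),\qquad\Psi=(H(\cdot,1),\ldots,H(\cdot,N)).$$
Then $\xi$ vanishes outside $V$. Also $\Psi(x)$ lies in the subspace $\R^{b}\subset\R^N$ spanned by the first $b=b(I_\lambda(x))$ coordinates.

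{\bf Step 4. The map $f$.} Given $f_0$, take $\Lambda$ as in Lemma \ref{coding}(3). For linear maps $R_i:(\R^q)^r\oplus\R^N\to\R^d$, put
$$f(x)=\Lambda\phi(x)+\sum_iw_i(x)R_i\big(\Phi(g_i^{-1}x),\Psi(g_i^{-1}x)\big)$$
and $M_i(v,v')=\Lambda v_i+R_i(v,v')$. Then
\begin{equation}\label{read}
f(g_ix)=M_i(\Phi(x),\Psi(x))\quad\text{when }g_ix\in T_i.
\end{equation}
We require $(M_i)_{i\in J_0}$ to be injective on $L^{(k)}\oplus\R^{m}$ for all $J_0\subset\{1,\ldots,r\}$, $L\in\mathcal L$ and $0\le k,m\le N$ such that this subspace has dimension at most $d|J_0|$. This excludes finitely many proper algebraic sets of tuples $(R_i)$. So we can also take the $R_i$ small enough that $\|f-\Lambda\phi\|\le\epsilon$.

{\bf Step 5. Decoding.} Suppose that $(x,y)$ satisfies \eqref{same}. Let $L,J_0$ be as in Step 2, and let $a,b$ denote the values at $I_\lambda(x)=I_\lambda(y)$. By \eqref{excess} and \eqref{ab},
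$$\dim(L^{(a)}\oplus\R^b)\le d|J_0|.$$
By \eqref{read}, each $M_i$ with $i\in J_0$ annihilates the vector
$$(\Phi(x)-\Phi(y),\Psi(x)-\Psi(y))\in L\oplus\R^b.$$
If $a=0$, this vector is zero by Step 4. If $a>0$, then $b=0$. In either case $\Psi(x)=\Psi(y)$.

Every translate of $(x,y)$ also satisfies \eqref{same}. Together with $I_\xi(x)=I_\xi(y)$, this shows that $H(gx,j)=H(gy,j)$ for all $g$ and $j$. By \eqref{route}, $\chi_j(\Phi(x))=\chi_j(\Phi(y))$ for $1\le j\le a$. Hence the vector above lies in $L^{(a)}\oplus\R^b$, and so it is zero. Applying this to all translates and using \eqref{recover}, we get $\phi(x)=\phi(y)$. Thus $\rho(x,y)<\epsilon$.
\end{proof}

\subsection{Recording the side information}

\begin{proposition}\label{record}
Suppose that $(X,G)$ has the weak marker property. Let $U_0,U_1,U_2$ be markers with $\overline{U_2}\subset U_1$ and $\overline{U_1}\subset U_0$. Suppose that $s_1\overline{U_0},\ldots,s_8\overline{U_0}$ are pairwise disjoint translates whose union $E$ satisfies \eqref{budget}. Let $f_1\in C(X,\R^d)$ be constant on each $s_j\overline{U_1}$, and assume that
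\begin{equation}\label{flag}
I_{f_1}(\overline{U_2})\cap I_{f_1}(X\setminus U_1)=\emptyset.
\end{equation}
Then $f_1$ lies in the closure of $\mathcal E_d$.
\end{proposition}
\begin{proof}
Condition \eqref{flag} is open. Take any $r>0$ so small that it holds for all maps within distance $r$ of $f_1$.

Let $\delta_n$ be given by Proposition \ref{relative} for $\epsilon=1/n$. By Lemma \ref{markers}, choose pairwise disjoint markers $V_n'\subset U_2$ with $\ocap(V'_n)\le\delta_n$, and markers $V_n$ with $\overline{V_n}\subset V_n'$. Let $\xi_n$ be the map provided for $V_n$, rescaled so that $\|\xi_n\|\le2^{-n}r$. Choose continuous $\beta_n:X\to[0,2^{-n}r]$ equal to $2^{-n}r$ on $V_n$ and to $0$ outside $V_n'$. Then
$$\zeta=\sum_n(\xi_n,\beta_n):X\to\R^8$$
is continuous, vanishes outside $U_2$, and has norm at most $r$. If the first seven coordinates of $\zeta(x)$ are not all zero, the eighth identifies the $n$ with $x\in V_n$. So $\zeta(x)$ determines every $\xi_n(x)$.

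Let $Q'_n=\{(x,y)\in Q_n:I_\zeta(x)=I_\zeta(y)\}$. The open set $\mathcal O(Q_n',E)$ is dense, by Proposition \ref{relative} applied with $\xi_m$ as $m\to\infty$. The Baire theorem gives $f\in\bigcap_n\mathcal O(Q_n',E)$ with $\|f-f_1\|\le r$. By the Tietze theorem there is $\tilde f$ with $\|\tilde f-f_1\|\le r$ such that $\tilde f=f$ outside $\bigcup_js_jU_0$ and
\begin{equation}\label{payload}
\tilde f(s_jx)=f_1(s_jx)+(\zeta_j(x),0,\ldots,0)\quad\text{for }x\in\overline{U_1},\ 1\le j\le8.
\end{equation}

Suppose that $I_{\tilde f}(x)=I_{\tilde f}(y)$. If one of $x,y$ lies in $U_2$, then both lie in $U_1$, by \eqref{flag} for $\tilde f$. In that case \eqref{payload} gives $\zeta(x)=\zeta(y)$. Otherwise $\zeta(x)=\zeta(y)=0$. The same applies to all translates, so $I_\zeta(x)=I_\zeta(y)$. Since $\tilde f=f$ outside $E$, the pair $(x,y)$ lies in no $Q_n'$. Hence $x=y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}(1)]
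A marker with $n$ disjoint translates has capacity at most $1/n$. After translating and shrinking such a marker for large $n$, we obtain markers $U_0,U_1,U_2$ and elements $s_1,\ldots,s_8$ as in Proposition \ref{record}, with $E\cap\overline{U_0}=\emptyset$. Take any $f_1$ which equals $(1,\ldots,1)$ on $\overline{U_2}$ and vanishes outside $U_1$. The proposition shows that $\mathcal E_d\ne\emptyset$.
\end{proof}

\subsection{Minimal systems}

\begin{proof}[Proof of Theorem \ref{main}]
If $X$ is finite, the injective maps are dense. Assume that $X$ is infinite. Then all orbits are infinite and every nonempty open set is a marker. Small neighbourhoods of a point have many disjoint translates, so the weak marker property holds. Given $f_0$ and $\epsilon>0$, we find a map $f_1$ as in Proposition \ref{record} with $\|f_1-f_0\|\le\osc(f_0,\epsilon)+\epsilon$.

Choose distinct points $x_0,s_1x_0,\ldots,s_8x_0$. Take an open neighbourhood $U_0$ of $x_0$ so small that the nine sets $\overline{U_0},s_j\overline{U_0}$ are disjoint and have diameter less than $\epsilon$, and that $E=\bigcup_{j=1}^8s_j\overline{U_0}$ satisfies \eqref{budget}. Take an open $U_1\ni x_0$ with $\overline{U_1}\subset U_0$. Lemmas \ref{coding} and \ref{average} give $\phi,\kappa,\Lambda$ and a finite $F\ni e$ with
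$$\sum_{g\in F}(\kappa+d1_E)(gx)<d|F|/2\quad\text{for all }x\in X.$$
By the Tietze theorem there is $f_2$ with $\|f_2-f_0\|\le\osc(f_0,\epsilon)$ which equals $\Lambda\phi$ outside $E$ and equals $f_0(s_jx_0)$ on $s_j\overline{U_1}$.

Let $N\subset\R^d$ be the image under $\Lambda$ of the union of the faces of $\Delta_q$ of dimension less than $d$. It is nowhere dense. Adding the inequalities for $x_0$ and $y$, we see that every $y\in X$ admits $g\in F$ with
\begin{equation}\label{spare}
gx_0\notin E,\qquad f_2(gy)\in N.
\end{equation}

Put $S=Fx_0\setminus E$; this finite set contains $x_0$. Choose vectors $v_p$, $p\in S$, of norm less than $\epsilon$ with $f_2(p)+v_p\notin N$. Choose $v_{x_0}$ first, so that $f_2(x_0)+v_{x_0}$ has distance $3r>0$ from the finite set $f_2(F^{-1}S)$. Then choose the others of norm less than $r$. Put
$$f_1=f_2+\sum_{p\in S}\beta_pv_p,$$
where the $\beta_p:X\to[0,1]$ are continuous, have disjoint supports in $X\setminus E$, and satisfy $\beta_p(p)=1$. Take the supports so small that, for $g\in F$ and $p\in S$:
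\begin{enumerate}
\item if $g^{-1}p=x_0$, then $g^{-1}\supp\beta_p\subset U_1$;
\item otherwise $g^{-1}\supp\beta_p$ misses $\supp\beta_{x_0}$, and $f_2$ varies by less than $r$ on it.
\end{enumerate}

Suppose that $I_{f_1}(y)=I_{f_1}(x_0)$, and take $g$ as in \eqref{spare}. Then $f_1(gy)=f_1(gx_0)\notin N$, so $gy\in\supp\beta_p$ for some $p$. In case (2), $f_1(y)$ would be within $2r$ of $f_2(F^{-1}S)$, contradicting $f_1(y)=f_1(x_0)$. Hence $y\in U_1$. Thus $I_{f_1}(x_0)$ is outside the compact set $I_{f_1}(X\setminus U_1)$, and \eqref{flag} holds for a small neighbourhood $U_2$ of $x_0$. By Proposition \ref{record}, $\mathcal E_d$ is dense.
\end{proof}

\subsection{Groups of subexponential growth}

\begin{proof}[Proof of Theorem \ref{second}(2)]
Fix $c$ with $\dim(X,G)<c<d/2$. Given $f_0$ and $\epsilon>0$, take $q,\phi,\kappa,\Lambda$ from Lemma \ref{coding}. By the Baire theorem, it suffices to approximate $\Lambda\phi$ by maps $f$ for which $I_f(x)=I_f(y)$ implies $\phi(x)=\phi(y)$.

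Choose a finite $F\ni e$ with $\sum_{g\in F}\kappa(gx)<c|F|$ for all $x$. Put $K=F\cup F^{-1}$ and $\theta=d/(2c)>1$. By subexponential growth there is $m\ge1$ with $2q|K^{2m}|<\theta^{m-1}$. Let $\mathcal H$ be the finite-dimensional space of tuples $h=(h_g)_{g\in F}$ of polynomial maps $\R^q\to\R^d$ of degree at most $2|K^{2m}|$, and put
$$f_h(x)=\sum_{g\in F}h_g(\phi(gx)).$$
The map $\Lambda\phi$ is of this form. We show that Lebesgue almost every $h\in\mathcal H$ works.

Consider $x,y$ with $\phi(x)\ne\phi(y)$. For finite $W\subset G$, let
$$P(W)=\bigcup_{v\in W,\ \phi(vx)\ne\phi(vy)}\{\phi(vx),\phi(vy)\},\qquad u(W)=\sum_{p\in P(W)}\dim p.$$
There is $n$ with $1\le n<2m$ and $u(K^{n+1})\le\theta u(K^{n-1})$. Otherwise $u(K^2)\ge1$, and $u(K^{2m})\ge\theta^{m-1}>2q|K^{2m}|$, which is impossible.

In the vector space with basis $[g,p]$, for $g\in F$ and $p\in\Delta_q$, consider the vectors
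$$r_v=\sum_{g\in F}\big([g,\phi(gvx)]-[g,\phi(gvy)]\big),\qquad v\in K^n.$$
After cancellation they involve only points of $P(K^{n+1})$. Let $r_{v_1},\ldots,r_{v_k}$ be a basis of their span. Here $k\ge1$, since $r_e\ne0$.

Fix $g\in F$. If $p\in P(gK^n)$, then $[g,p]$ has a nonzero coefficient in some $r_v$, and hence in some $r_{v_j}$. So $p$ is one of the points $\phi(gv_jx),\phi(gv_jy)$. As $K^{n-1}\subset gK^n$, we obtain
$$u(K^{n-1})\le\sum_{j=1}^k\big(\kappa(gv_jx)+\kappa(gv_jy)\big).$$
Averaging over $g\in F$ gives $u(K^{n-1})<2ck$. Therefore
\begin{equation}\label{count}
u(K^{n+1})<dk.
\end{equation}

List the distinct points of $P(K^{n+1})$ as $p_1,\ldots,p_s$, where $s\le2|K^{2m}|$. The equations $f_h(v_jx)=f_h(v_jy)$ have the form
\begin{equation}\label{linear}
\sum_{g\in F}\sum_{i=1}^sc_{j,(g,i)}h_g(p_i)=0,\qquad1\le j\le k,
\end{equation}
where the matrix $(c_{j,(g,i)})$ has rank $k$ and entries in $\{0,\pm1\}$. As $(x,y)$ varies, there are only finitely many possibilities for this matrix and for the open faces containing $p_1,\ldots,p_s$.

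Fix one possibility. The tuples of distinct points in these faces form a manifold, whose dimension is less than $dk$ by \eqref{count}. For each tuple, polynomial interpolation shows that \eqref{linear} defines a subspace of $\mathcal H$ of codimension $dk$. The solutions $(p_1,\ldots,p_s,h)$ thus form a smooth manifold of dimension less than $\dim\mathcal H$, and its projection to $\mathcal H$ has measure zero. Any $h$ outside these finitely many projections has the required property.
\end{proof}

Two questions remain. A positive answer to the first would allow $\dim$ to be replaced by $\mdim$ in Theorem \ref{main} for free actions.

\begin{question}
Is $\dim(X,G)=\mdim(X,G)$ for every free minimal action of a countably infinite amenable group?
\end{question}

\begin{question}
Does Theorem \ref{second}(2) hold for all countable amenable groups?
\end{question}

\begin{thebibliography}{99}
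\bibitem{Ad} S. Adams, \emph{Trees and amenable equivalence relations}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 1--14.
\bibitem{Au} J. Auslander, \emph{Minimal flows and their extensions}, North-Holland, Amsterdam, 1988.
\bibitem{D} D. Dou, \emph{Minimal subshifts of arbitrary mean topological dimension}, Discrete Contin. Dyn. Syst. \textbf{37} (2017), 1411--1424.
\bibitem{DZ} T. Downarowicz and G. Zhang, \emph{Symbolic extensions of amenable group actions and the comparison property}, Mem. Amer. Math. Soc. \textbf{281} (2023).
\bibitem{DL} A. Dranishnikov and M. Levin, \emph{A free $\Z$-action by isometries on a compact metric space which is not embeddable into a cubical shift}, arXiv:2508.14628.
\bibitem{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.
\bibitem{Gr} M. Gromov, \emph{Topological invariants of dynamical systems and spaces of holomorphic maps: I}, Math. Phys. Anal. Geom. \textbf{2} (1999), 323--415.
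\bibitem{GLT} Y. Gutman, E. Lindenstrauss and M. Tsukamoto, \emph{Mean dimension of $\Z^k$-actions}, Geom. Funct. Anal. \textbf{26} (2016), 778--817.
\bibitem{GuL} Y. Gutman and C. Liu, \emph{Generic sharp shift embedding for amenable group actions with the uniform Rokhlin property and comparison}, arXiv:2609.31735.
\bibitem{GQT} Y. Gutman, Y. Qiao and M. Tsukamoto, \emph{Application of signal analysis to the embedding problem of $\Z^k$-actions}, Geom. Funct. Anal. \textbf{29} (2019), 1440--1502.
\bibitem{GT} Y. Gutman and M. Tsukamoto, \emph{Embedding minimal dynamical systems into Hilbert cubes}, Invent. Math. \textbf{221} (2020), 113--166.
\bibitem{L} E. Lindenstrauss, \emph{Mean dimension, small entropy factors and an embedding theorem}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{89} (1999), 227--262.
\bibitem{LT} E. Lindenstrauss and M. Tsukamoto, \emph{Mean dimension and an embedding problem: an example}, Israel J. Math. \textbf{199} (2014), 573--584.
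\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological dimension}, Israel J. Math. \textbf{115} (2000), 1--24.
\bibitem{MU} A. Marks and S. Unger, \emph{Borel circle squaring}, Ann. of Math. (2) \textbf{186} (2017), 581--605.
\bibitem{M} T. Meyerovitch, \emph{A new notion of dimension for dynamical systems and shift embeddability}, arXiv:2601.13161.
\bibitem{N} P. Naryshkin, \emph{URP, comparison, mean dimension, and sharp shift embeddability}, arXiv:2410.01757.
\bibitem{S} R. Shi, \emph{A sharp embedding theorem for topological dynamical systems}, arXiv:2609.05664.
\end{thebibliography}

\end{document}
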